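\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ins}{\mathsf{P}}
\newcommand{\rec}{\mathsf{Q}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}

\title{Bases of quiver invariants via generalized pipe dream complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Escobar and M\'esz\'aros realized a family of pipe dream complexes as regular triangulations of root polytopes. Such triangulations describe Gr\"obner degenerations of rings of quiver invariants in which every vertex has dimension one. We construct such a degeneration for every quiver and every dimension vector: the products of paths and traces with few mutual crossings form a basis of the invariants. In particular we obtain an explicit basis of the ring of invariants of any number of $N\times N$ matrices, in every characteristic. For acyclic quivers we realize the underlying complex as a piecewise linear subdivision of a convex polytope, and we read off the volume and Ehrhart series of the polytope from the complex.
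\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we attach a simplicial complex $\Delta(Q,N)$ to every framed quiver $Q$ and dimension vector $N$, and we prove that the ring of invariants of $Q$ degenerates to the Stanley--Reisner ring of $\Delta(Q,N)$. The simplest quivers give the pipe dream complexes $PD(1^k\times\pi')$ with $\pi'$ dominant. The quiver with one vertex and $d$ loops gives a basis of the invariants of $d$ square matrices under simultaneous conjugation.

Knutson and Miller \cite{KM04,KM05} obtained pipe dream complexes by degenerating determinantal varieties, and they asked for geometric realizations of subword complexes; see \cite{BGS,Li} for recent progress on spheres. Escobar and M\'esz\'aros \cite{EM18,EM16}, building on \cite{Me}, realized the balls $PD(1\times\pi')$ by regular triangulations of root polytopes, with consequences for reduced forms and Ehrhart series. Up to cone points, these complexes are among the triangulations of flow polytopes of Danilov, Karzanov and Koshevoy \cite{DKK}. The toric ring of a flow polytope is the ring of invariants of an acyclic quiver with all dimensions equal to one. So a squarefree degeneration was known for acyclic quivers in dimension one and, by \cite{KM05}, for the quivers of Example \ref{ex:pipe} in higher dimension.

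For a general quiver, generators of the invariants are known \cite{Pr,LP,Do}, and so are the relations among them \cite{Ra,Pr,Zu}. These theorems do not say which products of traces form a basis. Such a basis is known in multilinear degree \cite{RSS} and for matrices of small size \cite{Te,Dr}. To our knowledge none was known in general, even for two $N\times N$ matrices.

Our main theorem provides one. The terms in it are defined in Sections \ref{sec:framed} and \ref{sec:inv}. For matrices, a monomial is free when no $N+1$ of its strands cross pairwise.

\begin{theorem}\label{thm:main}
Let $Q$ be a framed quiver and $N$ a dimension vector. Over any algebraically closed field, the free monomials form a basis of the ring of invariants $R(Q,N)$. Every other monomial is an integer combination of free monomials that are smaller in an explicit term order. Thus the initial ideal of the ideal of relations is the Stanley--Reisner ideal of $\Delta(Q,N)$.
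\end{theorem}

\begin{theorem}\label{thm:geom}
Suppose that $Q$ is acyclic and has a route. There is an explicit piecewise linear homeomorphism from $\Delta(Q,N)$ onto a rational convex polytope $\PP(Q,N)$ that is a bijection on the lattice points of all dilates. In particular $\Delta(Q,N)$ is a ball.
\end{theorem}

When all dimensions are one, the homeomorphism is linear on each face and we recover the triangulations of \cite{DKK}. In general it bends the faces, and we make no claim about realizations by straight simplices.

The proof borrows Lusztig's action of the symmetric group on functions on flags \cite{Lu}. It also uses the link between generic nilpotent matrices and antichains \cite{Ga,St}, and a refinement of flags in the manner of B\'edard \cite{Be}. A similar bound on mutual crossings appears in Reid's work on geodesic currents \cite{Re}. The new difficulty is that a trace closes up on itself, so one cycle may supply several strands of a crossing.

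The paper is organized as follows. Sections \ref{sec:framed} and \ref{sec:inv} contain the background on framed quivers and their invariants. In Section \ref{sec:basis} we prove Theorem \ref{thm:main}, and in Section \ref{sec:matrices} we apply it to matrices. In Section \ref{sec:vol} we prove Theorem \ref{thm:geom} and compute volumes and Ehrhart series. Section \ref{sec:bij} establishes a bijection used in Sections \ref{sec:basis} and \ref{sec:vol}; its proof is independent of both theorems.

\section{Background on framed quivers}\label{sec:framed}

A \textbf{quiver} $Q$ is a finite directed graph, with loops and multiple arrows allowed. An arrow may lack its tail, and is then an \textbf{input}, or its head, and is then an \textbf{output}, but not both. Inputs and outputs are called \textbf{terminal}. A \textbf{framing} consists, for each vertex, of a total order on its incoming arrows and a total order on its outgoing arrows. A \textbf{dimension vector} assigns an integer $N_v\ge1$ to each vertex $v$.

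A \textbf{route} is a directed walk that starts with an input and ends with an output. A \textbf{cycle} is a closed directed walk, taken up to rotation, that is not a power of a shorter one. A \textbf{passage} is a visit of a route or cycle to a vertex. Its \textbf{past} is the sequence of arrows met by walking backward from it, and its \textbf{future} is the sequence met by walking forward. These sequences are finite for routes and periodic for cycles. The framing orders the pasts at $v$ lexicographically, and likewise the futures.

\begin{definition}
Two passages through the same vertex \textbf{cross} if one has a strictly smaller past and a strictly larger future than the other.
\end{definition}

Introduce a variable $y_\rho$ for each route $\rho$ and a variable $y_{\gamma,j}$ for each cycle $\gamma$ and each $j\ge1$. The passages of $y_\rho$ are those of $\rho$, with weight $1$. The passages of $y_{\gamma,j}$ are those of $\gamma$, with weight $j$.

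\begin{definition}
A finite set of variables is \textbf{free} if, at every vertex $v$, each family of pairwise crossing passages of these variables has total weight at most $N_v$. The free sets form a simplicial complex $\Delta(Q,N)$. A monomial is \textbf{free} if the set of variables dividing it is free.
\end{definition}

\begin{example}\label{ex:pipe}
Let $Q$ be a directed path with one terminal arrow at each vertex. Let the terminal arrow come last in the order to which it belongs, and put $N_v=k$ for all $v$. A route is an arc $(a,z)$ from an input $a$ to a later output $z$, so the routes are the boxes of a Ferrers shape. Two routes cross when $a<a'<z<z'$. The minimal nonfaces are the antidiagonals of the $(k+1)\times(k+1)$ minors inside the shape. By \cite{KM05,SS}, the complex is, up to cone points, $PD(1^k\times\pi')$. Here $\pi'$ is the dominant permutation whose diagram is the shape with its first $k$ rows and columns removed. For $k=1$ the facets are the noncrossing alternating trees used in \cite{EM18}.
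\end{example}

We write a monomial as
\[
C=\prod_\rho y_\rho^{n_\rho}\ \prod_\gamma\prod_i y_{\gamma,\mu^\gamma_i},
\]
where each $\mu^\gamma$ is a partition. Its \textbf{strands} are $n_\rho$ numbered copies of each route $\rho$ and $|\mu^\gamma|$ numbered copies of each cycle $\gamma$. The $|\mu^\gamma|$ copies of one passage of $\gamma$ form a \textbf{bundle}. The \textbf{degree} of $C$ is the vector $m=(m_e)$, where $m_e$ is the number of times the strands traverse the arrow $e$. There are finitely many monomials of each degree.

The \textbf{past order} compares passages of strands through $v$ by past, then by future, then by copy number. The \textbf{future order} compares them by future, then by past, then by copy number. Two strands keep their relative position in both orders when they traverse an arrow together.

\section{Background on invariants of quivers}\label{sec:inv}

A representation of $Q$ assigns a matrix $X_e$ to each arrow. It maps a space of dimension $N_u$ at the tail $u$ to a space of dimension $N_v$ at the head $v$, and a missing end has dimension one. Let $R=R(Q,N)$ be the ring of polynomial functions on representations that are invariant under $\prod_v GL(N_v)$. Write $X_\rho$ and $X_\gamma$ for the composites along a route and a cycle. We regard monomials as elements of $R$ through
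\[
y_\rho\mapsto X_\rho,\qquad y_{\gamma,j}\mapsto \tr\Lambda^jX_\gamma .
\]
The monomials span $R$ in characteristic zero \cite{LP} and in positive characteristic \cite{Do}. To apply these theorems, join the missing ends to one extra vertex of dimension one. This does not change $R$, because scalars act trivially.

Unless stated otherwise we work over $\CC$. Let $R_m$ be the part of $R$ of degree $m_e$ in each $X_e$. It vanishes unless, at each $v$, the sums of $m_e$ over the incoming and over the outgoing arrows have a common value $m_v$.

Give the arrow $e$ the \textbf{slots} $(e,1),\dots,(e,m_e)$. Order the incoming slots at $v$ first by the framing and then by number, and do the same for the outgoing slots. A \textbf{diagram} is a tuple $w=(w_v)$, where $w_v\in S_{m_v}$ sends the incoming slots at $v$ to the outgoing ones. We multiply permutations from left to right. Following the slots decomposes $w$ into routes and closed walks. Let $[w]\in R_m$ be the product of the corresponding functions $X_\rho$ and traces. The group $\Gamma=\prod_eS_{m_e}$ acts on diagrams by renumbering slots.

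For a composition $\mu$, let $A_\mu=\sum\operatorname{sgn}(u)u$, summed over the permutations that preserve consecutive groups of sizes $\mu_1,\mu_2,\dots$. Put $\mu!=\prod\mu_i!$. Let $J_v\subseteq\CC[S_{m_v}]$ be the ideal generated by the antisymmetrizer of $N_v+1$ consecutive slots, with $J_v=0$ if $m_v\le N_v$. The following is the classical description of $R_m$.

\begin{lemma}\label{lem:sw}
The map $w\mapsto[w]$ identifies $R_m$ with the space of $\Gamma$-coinvariants of $\bigotimes_v\CC[S_{m_v}]/J_v$. Hence
\begin{equation}\label{eq:dim}
\dim R_m=\sum_{\lambda,\nu}\ \prod_v c^{\nu_v}_{(\lambda_e:\ e\text{ enters }v)}\ c^{\nu_v}_{(\lambda_e:\ e\text{ leaves }v)} .
\end{equation}
Here $c$ denotes Littlewood--Richardson coefficients, $\lambda_e\vdash m_e$ has at most one part if $e$ is terminal, and $\nu_v\vdash m_v$ has at most $N_v$ parts.
\end{lemma}

\begin{proof}
Polarize, so that each slot carries its own matrix. By Schur--Weyl duality the multilinear invariants form $\bigotimes_v\CC[S_{m_v}]/J_v$. The factor at $v$ is the sum of $S^\nu\otimes S^\nu$ over the Specht modules $S^\nu$ with at most $N_v$ rows. Undoing the polarization takes $\Gamma$-coinvariants. Restricting the Specht modules to Young subgroups gives \eqref{eq:dim}.
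\end{proof}

We also need a construction of Lusztig \cite{Lu}, which we prove in the form used here. Let $x$ be a nilpotent operator on an $n$-dimensional space, and let $\B(x)$ be the variety of $x$-stable complete flags. Constructible functions on $\B(x)\times\B(x)$ form an algebra under
\[
(K*K')(F,F'')=\int K(F,F')K'(F',F'')\,d\chi(F'),
\]
where we integrate against the Euler characteristic. Its identity is the indicator function $\delta$ of the diagonal. Put $p_i(F,F')=1$ if $F_j=F'_j$ for all $j\ne i$ and $xF_{i+1}\subseteq F_{i-1}$, and put $p_i(F,F')=0$ otherwise. The flags $F,F'$ are in \textbf{position} $w$ if $\dim(F_i\cap F'_j)=\#\{a\le i:w(a)\le j\}$ for all $i,j$.

\begin{lemma}\label{lem:lu}
The assignment $s_i\mapsto\delta-p_i$ extends to an algebra homomorphism $w\mapsto K_w$ on $\CC[S_n]$ with the following properties.
\begin{enumerate}
\item[(a)] If $K_w(F,F')\ne0$, then $\dim(F_i\cap F'_j)\ge\#\{a\le i:w(a)\le j\}$ for all $i,j$. That is, the position of $F,F'$ is at most $w$ in Bruhat order.
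\item[(b)] If $F,F'$ are in position $w$, then $K_w(F,F')=(-1)^{\ell(w)}$.
\item[(c)] $K_{A_\mu}(F,F')=1$ if $F$ and $F'$ refine the same partial flag of type $\mu$ and $x$ is zero on its graded pieces. Otherwise $K_{A_\mu}(F,F')=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $p_i*p_i=2p_i$ because $\chi(\mathbb P^1)=2$, and $p_i,p_j$ commute for $|i-j|>1$. The braid relation reduces to the identity
\[
p_1*p_2*p_1-p_1=p_2*p_1*p_2-p_2
\]
on a space of dimension three. If $x$ has rank two, then $p_1=p_2=0$. If $x$ has rank one, then $\B(x)$ consists of two lines meeting in a point, and $p_i$ is the indicator function of pairs on the $i$th line, so both sides vanish. If $x=0$, both sides equal $1$ everywhere.

A reduced word for $w$ expresses $K_w(F,F')$ as an integral over galleries of that type from $F$ to $F'$, with repeated flags allowed. This gives (a). In position $w$ there is exactly one gallery, and it has no repetition. Its subspaces are sums of spaces $F_i\cap F'_j$, so they are stable. A nilpotent operator on a plane with two stable lines is zero. Thus each step contributes $-1$, which gives (b).

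For (c), fix $F'$. The function $K_{A_\mu}(\cdot,F')$ is supported on flags with the same partial flag of type $\mu$ as $F'$. For $s_i$ in the Young subgroup we have $p_i*K_{A_\mu}=2K_{A_\mu}$. So if the function is nonzero at $F$, then all flags obtained by changing $F_i$ are stable and give the same value. Such changes connect all refinements of the partial flag. Hence the function is either zero, or constant on all refinements, and in the second case $x$ is zero on the graded pieces. If $x$ is zero on the graded pieces, choose $F$ opposite to $F'$ in each of them. Only the longest permutation contributes there, and it gives $1$ by (b).
\end{proof}

\section{Free monomials as a basis of the invariants}\label{sec:basis}

In this section we construct linear forms on $R_m$ that are triangular with respect to the monomials. We begin with the term order.

For $L\ge1$, the \textbf{$L$-past} of a passage consists of the first $L$ arrows of its past, or of the whole past if it is shorter. For a possible $L$-past $\alpha$ at $v$ and an arrow $e$ leaving $v$, put
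\[
r_C(L,\alpha,e)=\#\{\text{passages of strands of $C$ through $v$ with $L$-past}\le\alpha\text{ and outgoing arrow}\le e\}.
\]
The degree and the numbers $r_C(L',\cdot,\cdot)$ with $L'<L$ determine how many passages have each $L$-past. All the numbers together determine the strands, since long pasts identify the passages of cycles and the last passages of routes.

Fix a list of the triples $(L,\alpha,e)$ in which $L$ weakly increases, and fix a list of the cycles. For distinct monomials of the same degree, put $C\prec C'$ in two cases:
\begin{itemize}
\item $r_C>r_{C'}$ at the first triple where they differ;
\item $r_C=r_{C'}$, and the partition of $C$ is lexicographically larger at the first cycle where the partitions differ.
\end{itemize}
Compare different degrees by any term order. The resulting total order is compatible with multiplication.

\begin{theorem}\label{thm:forms}
For each free monomial $C$ of degree $m$ there is a linear form $\varphi_C$ on $R_m$ that takes integer values on monomials, satisfies $\varphi_C(C)=\pm1$, and vanishes on all monomials $C'\prec C$.
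\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:forms} the free monomials of degree $m$ are independent over $\CC$. By Theorem \ref{thm:bij} below, their number is $\dim R_m$. So they form a basis.

Expand a monomial $C'$ in this basis. The coefficients solve a triangular integer system with diagonal entries $\pm1$, so they are integers. If $C$ is the largest monomial that occurs, then $\varphi_C(C')\ne0$, and so $C\preceq C'$.

These expansions are identities between polynomials with integer coefficients, so they hold over every field. Since the monomials span the invariants \cite{Do}, the free monomials span them too. The invariants of degree $m$ with integer coefficients form a saturated lattice of rank $\dim_\CC R_m$. Hence the dimension of $R_m$ cannot drop modulo a prime, and the free monomials remain a basis.
\end{proof}

We prove Theorem \ref{thm:forms} in four lemmas.

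\begin{definition}
A \textbf{model} of degree $m$ consists of the following data.
\begin{itemize}
\item For each vertex, a space $V_v$ of dimension $m_v$ with a nilpotent operator $x_v$ such that $\dim\ker x_v\le N_v$.
\item For each vertex, two increasing $x_v$-stable filtrations of $V_v$, indexed by the incoming and by the outgoing arrows.
\item For each arrow, a space $V_e$ of dimension $m_e$ with a nilpotent operator $x_e$, such that $\dim\ker x_e\le1$ if $e$ is terminal.
\item At each end $v$ of each arrow $e$, an isomorphism of $(V_e,x_e)$ with the corresponding graded piece of $(V_v,x_v)$.
\end{itemize}
\end{definition}

A tuple $F=(F_e)\in\prod_e\B(x_e)$ refines the two filtrations of $V_v$ to flags $F_v^{\inn},F_v^{\out}\in\B(x_v)$. For a diagram $w$ define
\begin{equation}\label{eq:phi}
\varphi(w)=\int\prod_vK_{w_v}(F_v^{\inn},F_v^{\out})\,d\chi(F).
\end{equation}

\begin{lemma}\label{lem:form}
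For every model, $\varphi$ induces a linear form on $R_m$.
\end{lemma}

\begin{proof}
We use Lemma \ref{lem:sw}. Since $x_v$ has at most $N_v$ Jordan blocks, it is not zero on any subquotient of dimension $N_v+1$. So $\varphi$ vanishes on $J_v$ by Lemma \ref{lem:lu}(c).

Let $s$ exchange two consecutive slots of $e$. Inserting $s$ at either end of $e$ convolves the integrand, in the variable $F_e$, with the kernel $K_s$ on $\B(x_e)$. By Fubini's theorem the two insertions give the same integral. Inserting $s$ at both ends therefore changes nothing. If $e$ is terminal, then $x_e$ has one Jordan block and $K_s=\delta$. Thus $\varphi$ is $\Gamma$-invariant.
\end{proof}

Let $w^0$ be the diagram obtained from a monomial $C'$ by assigning the slots of each arrow to its strands in past order. Each bundle occupies consecutive slots, and $w^0$ preserves the order within it. Write $\eta^\gamma$ for the partitions of $C'$. Inserting a permutation into a bundle of $\gamma$ produces one factor $\tr X_\gamma^j$ for each of its cycles of length $j$. Hence
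\begin{equation}\label{eq:rep}
C'=\frac{[A\,w^0]}{\prod_\gamma\eta^\gamma!},
\end{equation}
where $A$ inserts $A_{\eta^\gamma}$ on the incoming slots of one bundle of each cycle $\gamma$.

\begin{lemma}\label{lem:int}
For every model and every monomial $C'$, the value $\varphi(C')$ is an integer.
\end{lemma}

\begin{proof}
Insert $A_{\eta^\gamma}$ into every bundle of $\gamma$, rather than into one. Since $A_\eta^2=\eta!A_\eta$, the result represents $MC'$, where $M=\prod_\gamma(\eta^\gamma!)^{|\gamma|}$ and $|\gamma|$ is the length of $\gamma$. At each vertex the antisymmetrizers can be written on the incoming side of $w^0_v$ or, equally well, on its outgoing side.

Pass to partial flags by forgetting the steps inside the antisymmetrized groups. By Lemma \ref{lem:lu}(c), the integrand of \eqref{eq:phi} depends only on these partial flags, and it vanishes unless the operators are zero on their graded pieces. Over such a partial flag the fiber is a product of complete flag varieties with Euler characteristic $M$. The integrand is integer valued, so the integral is divisible by $M$.
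\end{proof}

We now build a model from a free monomial $C$ with partitions $\mu^\gamma$. Take one \textbf{thread} of thickness $1$ for each copy of a route. For a cycle $\gamma$ take $\mu^\gamma_1$ threads, the $i$th of thickness $\#\{j:\mu_j^\gamma\ge i\}$. A \textbf{point} is a passage of a thread. Let $l(s)$ be the thickness of the thread of a point $s$. Let $i(s)$ be the number of that thread, with $i(s)=0$ on routes. Distinct points over the same passage of a cycle are called \textbf{tied}.

Let $\beta_e$ be the rank of $e$ among the incoming arrows at its head, and let $\psi_e$ be its rank among the outgoing arrows at its tail. Fix a small $\varepsilon>0$. We give each point real coordinates $b$ and $f$ so that
\begin{equation}\label{eq:baker}
b(s')=\beta_e+\varepsilon b(s),\qquad f(s)=\psi_e+\varepsilon f(s')
\end{equation}
whenever a thread goes from $s$ to $s'$ along $e$. On cycles these equations have a unique solution. At the first point of a route thread, with input $e$, put $b=\beta_e+\varepsilon\theta$. At its last point, with output $e$, put $f=\psi_e+\varepsilon\theta'$. Here the numbers $\theta\in(0,1)$ increase with the past order among the threads with a given input. The numbers $\theta'\in(0,1)$ increase with the future order among the threads with a given output.

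For small $\varepsilon$, the coordinate $b$ reproduces the past order and $f$ reproduces the future order, except that tied points have equal coordinates. For points at the same vertex write $t<s$ if $b(t)<b(s)$ and $f(t)<f(s)$. Two distinct points are incomparable exactly when they cross or are tied. Since $C$ is free, every antichain at $v$ has at most $N_v$ points.

For $t<s$ and a small $\kappa>0$ put
\[
\omega(t,s)=b(s)\bigl(f(s)-f(t)\bigr)
+\kappa\Bigl(i(s)\log\bigl(f(s)-f(t)\bigr)+i(t)\log\bigl(b(s)-b(t)\bigr)\Bigr)
+\kappa^2\,i(s)\,i(t).
\]
Let $V_v$ have a basis of vectors $s_1,\dots,s_{l(s)}$, where $s$ runs over the points at $v$. For a large real $z$ define
\[
x_vs_a=s_{a-1}\quad(a>1),\qquad x_vs_1=\sum_{t<s}z^{\omega(t,s)}\,t_{l(t)} .
\]
Filter $V_v$ by the incoming and by the outgoing arrows of the points. The operator $x_v$ is nilpotent and preserves both filtrations.

\begin{lemma}\label{lem:model}
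For small $\kappa$ and large $z$, these data extend to a model in which the identifications along arrows send each basis vector to a multiple of the next one on its thread. Transport once around a cycle acts on its threads by pairwise distinct scalars.
\end{lemma}

\begin{proof}
Suppose that $s,t$ go along $e$ to $s',t'$. By \eqref{eq:baker}, we have $t<s$ if and only if $t'<s'$, and in that case
\[
\omega(t',s')-\omega(t,s)=h(s)-h(t),\qquad\text{where }h(s)=\beta_ef(s')-\kappa\,i(s)\log\varepsilon .
\]
So $s_a\mapsto z^{-h(s)}s'_a$ intertwines the operators on the two graded pieces of $e$. Around a cycle, the sum of $h$ is a nonconstant affine function of the thread number. This gives the distinct scalars. The points on a terminal arrow form a chain, so the operator on its graded piece has one Jordan block.

It remains to bound $\dim\ker x_v$. The cokernel of $x_v$ is that of the matrix indexed by points with entries $z^{\omega(t,s)}$ for $t<s$, and $0$ elsewhere. By Dilworth's theorem the points at $v$ split into at most $N_v$ chains. Let $S$ be the set of points that are not minima of these chains, and let $T$ be the set of points that are not maxima. It suffices to show that the minor on $S$ and $T$ is nonzero. Its terms correspond to bijections $\tau:S\to T$ with $\tau(s)<s$, and the chains provide one. We show that exactly one of them maximizes $\sum_s\omega(\tau(s),s)$. The minor is then nonzero for large $z$.

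Order the points totally in two ways: let $<_b$ compare the pairs $(b,i)$, and let $<_f$ compare the pairs $(f,-i)$. Call $s,\hat s\in S$ a \emph{bad pair} if, with $t=\tau(s)$ and $\hat t=\tau(\hat s)$,
\[
s<_b\hat s,\qquad t<_f\hat t,\qquad \hat t<s .
\]
Then also $t<\hat s$, so we may exchange the two images. The first term of $\omega$ changes the sum by
\[
\bigl(b(\hat s)-b(s)\bigr)\bigl(f(\hat t)-f(t)\bigr)\ge0 .
\]
This vanishes only if $s,\hat s$ are tied or $t,\hat t$ are tied. If only $s,\hat s$ are tied, or only $t,\hat t$ are tied, then the coefficient of $\kappa$ changes by
\[
\bigl(i(\hat s)-i(s)\bigr)\log\frac{f(s)-f(t)}{f(s)-f(\hat t)}>0
\qquad\text{or}\qquad
\bigl(i(t)-i(\hat t)\bigr)\log\frac{b(\hat s)-b(t)}{b(s)-b(t)}>0,
\]
respectively. If both pairs are tied, that coefficient is unchanged, and the coefficient of $\kappa^2$ changes by $(i(\hat s)-i(s))(i(t)-i(\hat t))>0$. So for small $\kappa$ a maximizer has no bad pair.

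A bijection without bad pairs is unique. Indeed, run through $S$ in the order $<_b$. Then $\tau(s)$ must be the $<_f$-largest unused element of $T$ that is less than $s$.
\end{proof}

Let $\varphi_C$ be the linear form of this model. The next lemma, with Lemma \ref{lem:int}, completes the proof of Theorem \ref{thm:forms}.

\begin{lemma}\label{lem:tri}
If $\varphi_C(C')\ne0$, then $C\preceq C'$. Moreover $\varphi_C(C)=\pm1$.
\end{lemma}

\begin{proof}
For an $L$-past $\alpha$ at $v$, let $B_\alpha\subseteq V_v$ be spanned by the basis vectors with $L$-past at most $\alpha$. Let $O_e$ and $O_{<e}$ be spanned by those with outgoing arrow at most $e$ and less than $e$, respectively. Then $\dim(B_\alpha\cap O_e)=r_C(L,\alpha,e)$.

Represent $C'$ by \eqref{eq:rep}. Let $w$ be one of the diagrams in $Aw^0$, and suppose that its integrand in \eqref{eq:phi} is nonzero at $F$. Consider the following statement.
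\begin{quote}
$(*_L)$ The numbers $r_C(L',\cdot,\cdot)$ and $r_{C'}(L',\cdot,\cdot)$ agree for $L'<L$. For every $v$ and every $L$-past $\alpha$ at $v$, the space $B_\alpha$ is a member of $F_v^{\inn}$.
\end{quote}
The statement $(*_1)$ holds by construction. Assume $(*_L)$. The strands of $C'$ with $L$-past at most $\alpha$ then occupy the first $\dim B_\alpha$ incoming slots at $v$. Since $O_e$ is a member of $F^{\out}_v$, Lemma \ref{lem:lu}(a) gives
\[
r_C(L,\alpha,e)\ge r_{C'}(L,\alpha,e)\qquad\text{for all }\alpha,e .
\]
If one of these inequalities is strict, then $C\prec C'$.

Suppose that they are all equalities. Let $c$ be the number of passages of $C'$ with $L$-past at most $\alpha$ that leave along $e$. The diagram $w$ sends them to the first $c$ slots of $e$. Let $U\subseteq O_e$ be the member of $F_v^{\out}$ of dimension $\dim O_{<e}+c$. Lemma \ref{lem:lu}(a) gives
\[
\dim(B_\alpha\cap U)\ge r_{C'}(L,\alpha,e)=\dim(B_\alpha\cap O_e).
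\]
Thus $U$ contains $O_{<e}+(B_\alpha\cap O_e)$, and the two spaces are equal by dimension. So $F_e$ contains the span of the basis vectors on $e$ whose $L$-past at the tail is at most $\alpha$. Reading this at the head of $e$ gives $(*_{L+1})$.

We are left with the case $r_C=r_{C'}$. Then $C$ and $C'$ have the same strands, and only flags that refine the filtration by pasts contribute to the integral. Split $V_v$ into \emph{pieces}: a line for each point on a route, and a space of dimension $|\mu^\gamma|$ for each passage of a cycle $\gamma$. Points on routes with a common past form a chain. The operator has one Jordan block on the corresponding subquotient, so its only stable flag is the coordinate flag. Hence $F_v^{\inn}$ and $F^{\out}_v$ are both direct sums of flags in the pieces. The pieces appear in the order of the incoming and outgoing slots of $w^0_v$.

The position of these two flags is $w_v^0$ if they induce the same flag in every piece. Otherwise it has greater length. By Lemma \ref{lem:lu}(a) and (b), the kernel $K_{w_v^0}$ equals $(-1)^{\ell(w_v^0)}$ in the first case and $0$ in the second. So the flags in the successive pieces of a cycle are transported into one another, except where $A$ is inserted. Let $x_\gamma$ be the operator induced on that piece, and let $g_\gamma$ be the transport once around $\gamma$. We obtain
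\[
\varphi_C(C')=\pm\prod_\gamma\frac1{\eta^\gamma!}\int_{\B(x_\gamma)}K_{A_{\eta^\gamma}}(g_\gamma F,F)\,d\chi(F).
\]
By Lemma \ref{lem:lu}(c), the factor for $\gamma$ is the Euler characteristic of the set of $g_\gamma$-stable, $x_\gamma$-stable partial flags of type $\eta^\gamma$ with $x_\gamma$ zero on the graded pieces.

The Jordan blocks of $x_\gamma$ are the threads of $\gamma$, and $g_\gamma$ acts on them by distinct scalars. So each stable subspace is a sum of initial segments of threads, and each step of the partial flag takes at most one new vector from each thread. The factor is therefore the number of $0$--$1$ matrices with column sums $\eta^\gamma$ whose row sums form the partition conjugate to $\mu^\gamma$. By the Gale--Ryser theorem this number is zero unless $\mu^\gamma$ dominates $\eta^\gamma$, and it is one if $\eta^\gamma=\mu^\gamma$. Dominance implies lexicographic order, so the lemma follows.
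\end{proof}

\section{Reduced forms and invariants of matrices}\label{sec:matrices}

By Theorem \ref{thm:main}, every monomial has a unique reduced form, namely its expansion in free monomials. We now state the case of matrices on its own.

Let $X_1,\dots,X_d$ be generic $N\times N$ matrices, and take one vertex with $d$ loops, ordered in the same way at both ends. A cycle is a primitive cyclic word in the letters $X_i$, and a passage is a gap between two consecutive letters. Two gaps cross if the periodic words read leftward from them and the periodic words read rightward from them are in opposite lexicographic orders.

\begin{corollary}\label{cor:mat}
Over any algebraically closed field, the invariants of $X_1,\dots,X_d$ under simultaneous conjugation have a basis consisting of the products
\[
\prod_a\tr\Lambda^{j_a}X_{\gamma_a}
\]
in which every family of pairwise crossing gaps has total weight at most $N$. Here the $\gamma_a$ are primitive cyclic words, and a gap of the $a$th factor has weight $j_a$. In characteristic zero the corresponding products $\prod_a\tr X_{\gamma_a}^{j_a}$ also form a basis.
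\end{corollary}

\begin{proof}
The first statement is a case of Theorem \ref{thm:main}. Freeness depends only on the largest index $j$ used for each cycle, and it is preserved when that index decreases. By Newton's identities the two families therefore have the same span. They also have the same size in each degree.
\end{proof}

\begin{example}
Take two matrices $X<Y$. The three gaps of $XXY$ have pasts beginning with $XXY$, $XYX$, $YXX$ and futures beginning with $YXX$, $XYX$, $XXY$, respectively. They cross pairwise, so $\tr X^2Y$ is free exactly when $N\ge3$. For $N=2$ the functions $\tr X$, $\tr Y$, $\det X$, $\det Y$, $\tr XY$ form a face, in agreement with the classical fact that they are algebraically independent generators.
\end{example}

\begin{corollary}
For every $N$, the free monomials in two matrices $X<Y$ that involve neither $\det X$ nor $\det Y$ form a basis of the coordinate ring of the $SL_N(\CC)$ character variety of the free group of rank two.
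\end{corollary}

\begin{proof}
The passage of the cycle $X$ has the smallest past and the smallest future, so it crosses nothing. The same holds for $Y$, with largest in place of smallest. Hence $R$ is a free module over $\CC[\det X,\det Y]$ on the stated monomials. Since $GL_N$ is reductive, the coordinate ring in question is $R/(\det X-1,\det Y-1)$.
\end{proof}

\section{Volumes and Ehrhart series}\label{sec:vol}

In this section we define the polytope and the map of Theorem \ref{thm:geom}. We write $\ins(u)$ and $\rec(u)$ for the insertion and recording tableaux of a word $u$, and we refer to \cite{Fu} for the Robinson--Schensted--Knuth (RSK) correspondence. Let $U(\nu)$ be the tableau of shape $\nu$ whose $i$th row is filled with the letter $i$.

\begin{definition}
A \textbf{tableau flow} of degree $m$ consists of the following data.
\begin{itemize}
\item A partition $\lambda_e\vdash m_e$ for each arrow, with at most one part if $e$ is terminal, and a partition $\nu_v\vdash m_v$ for each vertex.
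\item At each vertex $v$, semistandard tableaux $T_e$ of shapes $\lambda_e$ for the incoming arrows, whose plactic product in the order of the framing is $U(\nu_v)$.
\item At each vertex $v$, tableaux $T'_e$ with the same properties for the outgoing arrows.
\end{itemize}
It is \textbf{$N$-bounded} if each $\nu_v$ has at most $N_v$ parts.
\end{definition}

By the Littlewood--Richardson rule, the right side of \eqref{eq:dim} counts the $N$-bounded tableau flows of degree $m$. Take as coordinates the numbers of occurrences of each letter in each row of each tableau. A product of tableaux equals $U(\nu)$ exactly when the concatenation of their row words is a reverse lattice word of content $\nu$. So the $N$-bounded tableau flows are the lattice points of a rational polyhedral cone. For acyclic $Q$, let $\PP(Q,N)$ be its slice on which the numbers $|\lambda_e|$ of the inputs add up to $1$.

Let $C$ be any monomial. Modify the future order inside each bundle of a cycle $\gamma$: cut the copies into consecutive groups of sizes $\mu^\gamma_1,\mu_2^\gamma,\dots$ and reverse each group. Define $\pi_v\in S_{m_v}$ by listing the passages of strands through $v$ in past order and recording their ranks in the modified future order. The longest decreasing subsequence of $\pi_v$ has length equal to the largest weight of a crossing family at $v$.

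The incoming arrows cut the positions of $\pi_v$ into intervals, the \textbf{in-blocks}. The outgoing arrows cut its values into intervals, the \textbf{out-blocks}. The strands on an arrow $e$ form the same pattern $\sigma_e$ at both ends of $e$, and $\sigma_e$ is the identity if $e$ is terminal. Let $\nu_v$ and $\lambda_e$ be the RSK shapes of $\pi_v$ and $\sigma_e$.

For a permutation $\pi$ of shape $\nu$, let $Y(\pi)$ be the word with insertion tableau $U(\nu)$ and recording tableau $\rec(\pi)$. Let $T_e$ be the insertion tableaux of the factors of $Y(\pi_v)$ in the in-blocks. Obtain $T'_e$ in the same way from $\pi_v^{-1}$ and the out-blocks. The recording tableau of a factor of a word depends only on the recording tableau of the word, so these tableaux have shapes $\lambda_e$. They form a tableau flow $\Psi(C)$.

\begin{theorem}\label{thm:bij}
For every framed quiver, $\Psi$ is a bijection from monomials of degree $m$ to tableau flows of degree $m$. A monomial $C$ is free if and only if $\Psi(C)$ is $N$-bounded. In particular there are exactly $\dim_\CC R_m$ free monomials of degree $m$.
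\end{theorem}

We prove this in Section \ref{sec:bij}.

\begin{proof}[Proof of Theorem \ref{thm:geom}]
There are no cycles and finitely many routes, so a monomial is a vector $(n_\rho)$. The free monomials are the lattice points of the cone over $\Delta(Q,N)$ in $\mathbb R^{\text{routes}}$.

Let $M_v$ be the matrix whose entry $(\alpha,\alpha')$ is the multiplicity of the route with past $\alpha$ and future $\alpha'$ at $v$. Then $\pi_v$ is the standardization of the word of $M_v$. To compute $Y(\pi_v)$, apply RSK to $M_v$, replace the insertion tableau by $U(\nu_v)$, and invert RSK. Applying RSK to blocks of rows of the result gives the $T_e$. The $T'_e$ come in the same way from the transpose of $M_v$. On matrices of a fixed size, RSK and its inverse extend to continuous, positively homogeneous, piecewise linear maps with integer coefficients \cite{NY}. Hence so does $\Psi$.

By Theorem \ref{thm:bij} and homogeneity, $\Psi$ is a bijection between the rational points of the cone over $\Delta(Q,N)$ and those of the cone over $\PP(Q,N)$. Its image is closed, so it is onto. On two domains of linearity, the pairs of points with equal images form a rational polyhedral cone. If this cone contained a pair of distinct points, it would contain a rational one. So $\Psi$ is injective. Finally, $\sum n_\rho$ equals the sum of $|\lambda_e|$ over the inputs. Thus $\Psi$ restricts to a homeomorphism of the compact slices and matches the lattice points of their dilates.
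\end{proof}

\begin{corollary}\label{cor:ehr}
Under the hypotheses of Theorem \ref{thm:geom}, let $\PP=\PP(Q,N)$, and let $i(\PP,n)$ be the number of lattice points of $n\PP$. Then $\Delta(Q,N)$ is pure, its number of facets is the normalized volume of $\PP$, and
\[
\sum_{n\ge0}i(\PP,n)\,t^n=\frac{h(\Delta(Q,N),t)}{(1-t)^{\dim\PP+1}} .
\]
\end{corollary}

\begin{proof}
The complex is a ball of dimension $\dim\PP$. The left side is the Hilbert series of its Stanley--Reisner ring.
\end{proof}

In Example \ref{ex:pipe} the numerator is the $\beta$-Grothendieck specialization $\mathfrak G^{\,t-1}_{1^k\times\pi'}(\mathbf 1)$, by \cite{Me}. For $k=1$ this is the numerator found in \cite{EM18}. If all $N_v=1$, then a tableau flow is an ordinary integer flow, and $\Psi$ is the linear map that adds up routes. In that case $\Delta(Q,N)$ is a unimodular triangulation of the flow polytope, and it is regular by Theorem \ref{thm:main}.

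\section{Bijectivity of the map $\Psi$}\label{sec:bij}

This section is devoted to the proof of Theorem \ref{thm:bij}. We use three standard facts \cite{Fu,Ha}. A dual Knuth move on a permutation is a Knuth move on its inverse.

\begin{enumerate}
\item[(K1)] A Knuth move on three consecutive positions of a word preserves $\ins$. Whether it applies, and how it changes $\rec$, depends only on $\rec$ and on the positions. Words with the same $\ins$ are connected by Knuth moves. The same statements hold for dual Knuth moves, with $\ins$ and $\rec$ exchanged.
\item[(K2)] The recording tableau of a factor of a word depends only on the recording tableau of the word.
\item[(K3)] On the subword formed by an interval of values, a Knuth move acts either trivially or as a Knuth move on the same three letters.
\end{enumerate}

Let $C$ and $C'$ be monomials with $\Psi(C)=\Psi(C')$, and mark the objects attached to $C'$ with a prime. The strands on an arrow $e$ are listed in past order. Their $L$-pasts at the tail of $e$ therefore cut the positions of $\sigma_e$ into labeled intervals, which we call the \textbf{$L$-intervals}. There is a single interval if $L=0$ or if $e$ is an input.

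\begin{lemma}\label{lem:windows}
For every $L\ge0$ and every arrow $e$, the monomials $C$ and $C'$ have the same $L$-intervals on $e$. Moreover, Knuth moves inside these intervals turn $\sigma_e$ into a permutation with recording tableau $\rec(\sigma'_e)$.
\end{lemma}

\begin{proof}
We use induction on $L$. For $L=0$ the statement holds because $\sigma_e$ and $\sigma_e'$ have the same shape. For an input it is trivial.

Assume the statement for $L$ and fix a vertex $v$. The $L$-intervals of the incoming arrows are the intervals into which the $(L+1)$-pasts at $v$ cut the positions of $\pi_v$, and also those of $\pi_v'$. Perform on $\pi_v$ the Knuth moves supplied by the induction hypothesis, and call the result $\tilde\pi$. In each in-block, the factors of $\tilde\pi$ and $\pi'_v$ have the same recording tableau.

By (K1), these moves act on $Y(\pi_v)$ as Knuth moves inside in-blocks, so they preserve the tableaux $T_e$. Thus, in each in-block, the factors of $Y(\tilde\pi)$ and $Y(\pi'_v)$ have the same insertion tableau. By (K2) they have the same recording tableau. So $Y(\tilde\pi)=Y(\pi_v')$, that is,
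\[
\rec(\tilde\pi)=\rec(\pi_v').
\]

We also have $\ins(\tilde\pi)=\ins(\pi_v)$, so $Y(\tilde\pi^{-1})=Y(\pi_v^{-1})$. Since $C$ and $C'$ have the same tableaux $T'_e$, Knuth moves inside out-blocks turn this word into $Y((\pi_v')^{-1})$. By (K1), the corresponding dual Knuth moves turn $\ins(\tilde\pi)$ into $\ins(\pi_v')$ and fix $\rec(\tilde\pi)$. They therefore turn $\tilde\pi$ into $\pi'_v$.

We have passed from $\pi_v$ to $\pi'_v$ in two stages: first by Knuth moves inside intervals of constant $(L+1)$-past, and then by dual Knuth moves inside out-blocks. Let $e$ leave $v$. Neither stage changes the number of values of the out-block of $e$ in any of these intervals. So the $(L+1)$-intervals on $e$ agree. By (K3), the first stage acts on $\sigma_e$ by Knuth moves inside these intervals. The second stage acts on it by dual Knuth moves, which preserve its recording tableau. This proves the statement for $L+1$.
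\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bij}]
Suppose that $\Psi(C)=\Psi(C')$, and take $L$ large in Lemma \ref{lem:windows}. The equality of the $L$-intervals shows that $C$ and $C'$ have the same strands. Each bundle is then an $L$-interval. Knuth moves inside intervals preserve the shape of the factor of $\sigma_e$ in each interval, and by (K2) that shape is determined by $\rec(\sigma_e)$. For a bundle of $\gamma$, the shape is the conjugate of $\mu^\gamma$. So the partitions of $C$ and $C'$ agree, and $C=C'$. Thus $\Psi$ is injective.

The map $\Psi$ does not depend on $N$. Choose $N_v\ge m_v$ for all $v$. Then \eqref{eq:dim} counts all tableau flows of degree $m$. The monomials of degree $m$ span $R_m$, so there are at least that many monomials. Hence $\Psi$ is a bijection.

Now let $N$ be arbitrary. By Schensted's theorem, the number of parts of $\nu_v$ is the length of the longest decreasing subsequence of $\pi_v$. So $C$ is free if and only if $\Psi(C)$ is $N$-bounded. The last statement follows from \eqref{eq:dim}.
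\end{proof}

\end{document}
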